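\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\bfe}{\mathbf e}
\newcommand{\Hyp}{\mathrm R}
\newcommand{\eps}{\varepsilon}

\title[Endpoint restriction for the cone]{Restriction for a conic section implies the endpoint restriction estimate for the cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nicola proved that the restriction conjecture for the sphere, the paraboloid or the hyperboloid in $\R^n$ implies the restriction conjecture for the cone in $\R^{n+1}$. We weaken the hypothesis and strengthen the conclusion. Let $p=2n/(n-1)$. A single $L^s\to L^s$ extension estimate for a piece of one of these surfaces, with $s>p$ close enough to $p$, implies that the extension operator of the whole cone maps $L^p$ to $L^{p,\infty}$. Both Lorentz exponents are optimal, and the analogous estimate is false for the sphere and the paraboloid. The hypothesis is classical for $n=2$, and for $n\ge3$ it follows from OpenAI's recent work on local smoothing.
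\end{abstract}

\maketitle

\section{Introduction}

Throughout, $n\ge2$ and
\[
d=n-1,\qquad N=n+1,\qquad p=\frac{2n}{n-1}=2+\frac2d .
\]
Let $\mathcal C=\{(\xi,|\xi|):\xi\in\R^n\setminus\{0\}\}$ be the light cone, with the Lorentz invariant measure $d\sigma=d\xi/|\xi|$. The restriction conjecture for the whole cone is the estimate
\begin{equation}\label{conj}
\|(f\,d\sigma)^\vee\|_{L^b(\R^{n+1})}\lesssim\|f\|_{L^a(d\sigma)},\qquad b=\tfrac{n+1}{n-1}\,a'>p .
\end{equation}
This paper is about its endpoint $a=b=p$.

\subsection{Previous results}
Nicola \cite[Theorem 1.1]{Nicola} showed that a restriction estimate for the sphere, the paraboloid or the hyperboloid in $\R^n$ implies the estimate with the same exponents for the cone in $\R^{n+1}$. So each of these three restriction conjectures implies \eqref{conj}. For compact pieces of the cone, the conjecture was proved directly by Barcel\'o \cite{Barcelo} for $n=2$, by Wolff \cite{Wolff} for $n=3$, and by Ou and Wang \cite{OW} for $n=4$.

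Consider the following statement.

\medskip\noindent
$\Hyp(s)$: \emph{there is a nonempty, bounded, relatively open subset $\Sigma$ of one of the surfaces $|\zeta|=1$, $\zeta_n=|\zeta'|^2/2$, $\zeta_n=\sqrt{1+|\zeta'|^2}$ in $\R^n$ such that}
\[
\|(g\,d\sigma_\Sigma)^\vee\|_{L^s(\R^n)}\lesssim\|g\|_{L^s(\Sigma)} .
\]

Each of the three restriction conjectures contains $\Hyp(s)$ for all $s>p$. For $n=2$ this range is due to Fefferman and Zygmund \cite{Fefferman,Zygmund}. In 2026, preprints of OpenAI established it for $n=3$ \cite{OAI3} and then, through the local smoothing conjecture, for all $n$ \cite[Corollary 9.3]{OAI}. See also Chung \cite{Chung}, who restates that result and adds the scaling line for the sphere. With Nicola's theorem, these works give \eqref{conj} in all dimensions.

At the exponent $p$ itself, the estimates of \cite{OAI} are local and lose a factor $R^\eps$ on a ball of radius $R$. The related critical local smoothing and square function estimates in \cite{XWang,Temur} lose powers of $\log R$. For the slices a loss cannot be avoided, even in weak norms. Beckner, Carbery, Semmes and Soria \cite{BCSS} proved that the restricted weak type endpoint estimate fails for the sphere; see \cite{Acharyya} for quantitative versions and for the paraboloid. Hence a transference argument that preserves exponents cannot give an endpoint estimate for the cone.

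\subsection{New results}

\begin{theorem}\label{main}
For every $n\ge2$ there is $\eta_n>0$ with the following property. If $\Hyp(s)$ holds for one exponent $s\in(p,p+\eta_n]$, then
\begin{equation}\label{endpoint}
\|(f\,d\sigma)^\vee\|_{L^{p,\infty}(\R^{n+1})}\lesssim\|f\|_{L^p(\mathcal C,d\sigma)},\qquad p=\frac{2n}{n-1},
\end{equation}
for all $f\in L^1\cap L^p(\mathcal C,d\sigma)$.
\end{theorem}

Interpolation between \eqref{endpoint} and the trivial $L^1\to L^\infty$ bound gives all of \eqref{conj}. Thus one non-sharp estimate for one piece of one slice implies the full conjecture for the whole cone, together with its endpoint.

\begin{corollary}\label{cor}
Let $n=2$, or let $n\ge3$ and take $\Hyp(s)$, $s>p$, from \cite{OAI}. Then:
\begin{enumerate}
\item[(a)] The estimate \eqref{endpoint} holds. Equivalently,
\[
\|\widehat F\|_{L^{\frac{2n}{n+1}}(\mathcal C,d\sigma)}\lesssim\|F\|_{L^{\frac{2n}{n+1},1}(\R^{n+1})} .
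\]
\item[(b)] If $f$ is supported in $1\le|\xi|\le2$ and $R\ge2$, then
\[
\|(f\,d\sigma)^\vee\|_{L^p(B(0,R))}\lesssim(\log R)^{1/p}\|f\|_{L^p(d\sigma)} .
\]
\item[(c)] These bounds are optimal. In \eqref{endpoint}, $L^{p,\infty}$ cannot be replaced by $L^{p,r}$ with $r<\infty$, and $L^p$ cannot be replaced by $L^{p,r}$ with $r>p$. The factor $(\log R)^{1/p}$ in {\rm(b)} is sharp.
\end{enumerate}
\end{corollary}

To my knowledge, \eqref{endpoint} was not known in any dimension. A comparable endpoint estimate for nondegenerate curves in three or more dimensions is due to Bak, Oberlin and Seeger \cite{BOS}.

The only deep result used in the proof of Theorem \ref{main} is the decoupling theorem of Bourgain and Demeter \cite{BD}. The preprint \cite{OAI}, whose proof I have not checked, is used only to supply the hypothesis in Corollary \ref{cor} for $n\ge3$. The number $\eta_n$ is explicit but very small.

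The main step is an estimate for two transverse waves strictly below the exponent $p$. Let $Q=[0,1)^d$ and $\gamma(\omega)=(\omega,1,|\omega|^2/2)$. For $f$ on $Q\times[1,2]$ put
\[
Ef(z)=\int_Q\int_1^2e^{2\pi i\rho\,z\cdot\gamma(\omega)}f(\omega,\rho)\,d\rho\,d\omega,\qquad z=(x,y,t)\in\R^d\times\R\times\R .
\]
This is the extension operator for a piece of the cone in null coordinates. We write $\|f\|_a$ for the norm in $L^a(Q\times[1,2])$. Call $f_1,f_2$ \emph{separated} if $f_i$ vanishes for $\omega\notin U_i$, where $U_1,U_2\subset Q$ are at distance at least $1/4$.

\begin{theorem}\label{broad}
There are $\eta_n>0$ and $q=q(n)\in(2,p)$ such that, if $\Hyp(s)$ holds for some $s\in(p,p+\eta_n]$, then
\[
\bigl|\{z\in\R^N:|Ef_1(z)|>h,\ |Ef_2(z)|>h\}\bigr|\lesssim h^{-q}\bigl(\|f_1\|_q^q+\|f_2\|_q^q\bigr)
\]
for all $h>0$ and all separated $f_1,f_2$ with values in a separable Hilbert space.
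\end{theorem}

For comparison, the threshold $2(n+3)/(n+1)$ in the bilinear theorem of Wolff and Tao \cite{Wolff,TaoNull}, which concerns $L^2$ data, lies below $p$ only when $n=2$.

\subsection{Method}
Let $X$ be a set on which two transverse waves have size $h$. Informally, let $\phi(r)$ be $r$ times the ratio of the $L^2$ mass on $X$ to the $L^2$ mass on the $r$-neighbourhood of $X$. Trivially $\phi(r)\lesssim r$. We combine Nicola's slicing argument, refined decoupling, and an energy estimate on null hyperplanes. If $|X|$ is nearly $h^{-p}$, they give
\[
\phi(r^2)\lesssim\phi(r)^{2-2/d}
\]
up to small losses. The exponent is less than $2$, so iteration makes $\phi$ almost bounded at a large scale. This contradicts conservation of energy and proves Theorem \ref{broad}. A stopping time argument then sums over angular scales without loss, and a further argument sums over dyadic shells.

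Several ideas come from earlier work. Refined decoupling is due to Guth, Iosevich, Ou and Wang \cite{GIOW} and, independently, Du and Zhang; a version for planks in $\R^3$ is in \cite{GGGHMW}. We prove the form we need. Playing it against an $L^2$ estimate is the strategy of Wang and Wu \cite{WW}. Transverse energy estimates are central in \cite{Wolff,TaoNull}. Our choice of the largest scale follows Tao's $\eps$-removal argument \cite{TaoBR}. The stopping time is a variant of the reductions in \cite{TVV,BG}.

\section{Notation and elementary facts}

Implicit constants may depend on $n$, $s$, $\Sigma$ and the constant in $\Hyp(s)$. For a cube $\tau\subset Q$ define a norm on $\R^N$ by
\[
|z|_\tau=\sup_{\omega\in\tau}|z\cdot\gamma(\omega)| .
\]
In physical space we use $|z|:=|z|_Q$ in place of the Euclidean norm. Balls are closed, and a set is $r$-separated if its distinct points are at distance greater than $r$. Let $\bfe=(0,1,0)$, so that $\bfe\cdot\gamma\equiv1$.

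For $\tau=c+\ell Q$ put $L_\tau z=(\ell(x+tc),\,z\cdot\gamma(c),\,\ell^2t)$. Then $z\cdot\gamma(c+\ell\omega)=L_\tau z\cdot\gamma(\omega)$. Hence $|z|_\tau=|L_\tau z|$ and
\begin{equation}\label{rescale}
E(f1_\tau)(z)=\ell^d\,Ef^\tau(L_\tau z),\qquad f^\tau(\omega,\rho)=f(c+\ell\omega,\rho),\qquad \det L_\tau=\ell^N .
\end{equation}
The norm $|z|_\tau$ increases with $\tau$, and
\begin{equation}\label{norms}
\ell^2|z|\lesssim|z|_\tau\le|z\cdot\gamma(\omega)|+C\ell|z|\qquad\text{for every }\omega\in\tau .
\end{equation}
Plancherel's theorem in $y$ and the Cauchy--Schwarz inequality in $\omega$ give
\begin{equation}\label{line}
\int_\R|E(f1_\tau)(z+y\bfe)|^2\,dy\le|\tau|\,\|f1_\tau\|_2^2 .
\end{equation}

Fix $M=10N$ and let $w(v)=c_N(1+|v|)^{-M}$, normalised to have integral $1$. Define the probability densities
\[
w_r(v)=r^{-N}w(v/r),\qquad \pi_\tau(v)=\ell^Nw(L_\tau v).
\]
Fix a Schwartz function $\psi$ with $|\psi|\ge1$ on the unit ball and with $\widehat\psi$ supported in a Euclidean ball of small radius $c_0=c_0(n)\le1$ about the origin. For $B=B(z_B,r)$ put $\psi_B(z)=\psi((z-z_B)/r)$.

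Let $r\ge1$ be a power of $2$, and let $\cD_r$ be the set of dyadic subcubes of $Q$ of side $1/r$. For scalar $f\in L^2$ write $u=Ef$ and $u_\theta=E(f1_\theta)$, and define
\[
W_\theta=|u_\theta|^2*\pi_\theta,\qquad W_r=\sum_{\theta\in\cD_r}W_\theta,\qquad A_r=W_r*w_r .
\]
For a pair $f_1,f_2$ we write $u_i$, $W_{i,r}$, $A_{i,r}$, and so on.

\begin{lemma}\label{basic}
We have
\begin{gather}
W_\theta(z+v)\le(1+|v|_\theta)^MW_\theta(z),\qquad A_r(z+v)\le(1+|v|/r)^MA_r(z),\label{temperate}\\
|u_\theta|^2\lesssim W_\theta,\qquad r^{-d}|u|^2\lesssim W_r\le\|f\|_2^2,\qquad r^{-N}W_r\lesssim A_r\le\|f\|_2^2,\label{crude}\\
\sum_{\tau\in\cD_{r'}}|u_\tau|^2*w_r\lesssim A_r\qquad(1\le r'\le r).\label{orth}
\end{gather}
In particular $|u|^2*w_r\lesssim A_r$.
\end{lemma}

\begin{proof}
The bounds \eqref{temperate} follow from $w(z+v)\le(1+|v|)^Mw(z)$.

By \eqref{rescale} it suffices to prove $|u_\theta|^2\lesssim W_\theta$ for $\theta=Q$. In that case $u=u*\chi$ for a fixed Schwartz function $\chi$, so $|u|^2\lesssim|u|^2*w$. The other bounds in \eqref{crude} follow from Cauchy--Schwarz and the fact that $W_r$ is essentially constant on unit balls.

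For a ball $B$ of radius $r$, the functions $\psi_Bu_\theta$, $\theta\in\cD_r$, have boundedly overlapping Fourier supports. Hence $\sum_{\tau\in\cD_{r'}}\|\psi_Bu_\tau\|_2^2\lesssim\sum_{\theta\in\cD_r}\|\psi_Bu_\theta\|_2^2$. Average over the centre of $B$ against a translate of $w_r$. Since $|\psi|^2*w\approx w$ and $|u_\theta|^2\lesssim W_\theta$, we obtain \eqref{orth}.
\end{proof}

\section{Three estimates at a fixed scale}

\subsection{Slicing}
This is the only place where the hypothesis is used. We follow Nicola's argument, with Plancherel's theorem in place of the Hausdorff--Young inequality. This yields a negative power of $r$.

\begin{lemma}\label{slice}
If $\Hyp(s)$ holds and $2\le s<\infty$, then $\int_{\R^N}A_r^{s/2}\lesssim r^{1-s/2}\|f\|_s^s$.
\end{lemma}

\begin{proof}
Let $\mathcal H=\bigoplus_{\theta\in\cD_r}L^2(\pi_\theta(v)dv)$ and
\[
F(\omega,\rho)=\bigl(1_\theta(\omega)f(\omega,\rho)e^{-2\pi i\rho\,v\cdot\gamma(\omega)}\bigr)_{\theta,v}\in\mathcal H .
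\]
Then $|F|=|f|$ and $|EF|^2=W_r$.

The set $\{\lambda(\zeta,1):\zeta\in\Sigma,\ \lambda>0\}$ is a relatively open part of the null cone of a quadratic form of signature $(n,1)$. The vectors $\gamma(\omega)$ lie on the null cone of another such form. The orthogonal group of such a form is transitive on nonzero null vectors. So some linear isomorphism maps the second null cone to the first and sends $\gamma(0)$ into $\Sigma\times\{1\}$. Precompose it with the linear map $\gamma(\omega)\mapsto\gamma(\eps\omega)$ for a small $\eps>0$. We obtain an invertible linear map $L$ with
\[
L\gamma(\omega)=a(\omega)(\zeta(\omega),1),\qquad\omega\in\overline Q,
\]
where $a$ is smooth and positive and $\zeta$ is a smooth embedding of $\overline Q$ in $\Sigma$.

Change variables to $\zeta=\zeta(\omega)$ and $\lambda=\rho a(\omega)$. For $(x',y')\in\R^n\times\R$ this gives
\[
EF(L^{T}(x',y'))=\int_Ie^{2\pi i\lambda y'}(g_\lambda\,d\sigma_\Sigma)^\vee(\lambda x')\,d\lambda .
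\]
Here $I\subset(0,\infty)$ is a fixed compact interval and $\int_I\|g_\lambda\|_{L^s(\Sigma;\mathcal H)}^s\,d\lambda\lesssim\|f\|_s^s$. By Plancherel,
\[
G(x'):=\int_\R W_r(L^T(x',y'))\,dy'=\int_I|(g_\lambda\,d\sigma_\Sigma)^\vee(\lambda x')|^2\,d\lambda .
\]
By the Marcinkiewicz--Zygmund theorem, $\Hyp(s)$ also holds for $\mathcal H$-valued functions. Minkowski's and H\"older's inequalities therefore give
\[
\|G\|_{s/2}\lesssim\int_I\|g_\lambda\|_s^2\,d\lambda\lesssim\|f\|_s^2 .
\]
Finally,
\[
w_r(L^T(x',y'))\lesssim r^{-n}(1+|x'|/r)^{-n-1}\cdot r^{-1}(1+|y'|/r)^{-2}.
\]
The first factor is bounded in $L^1(\R^n)$, and the second has $L^{s/2}(\R)$ norm $O(r^{2/s-1})$. Young's inequality in $y'$ and then in $x'$ gives $\|W_r*w_r\|_{s/2}\lesssim r^{2/s-1}\|G\|_{s/2}$.
\end{proof}

\subsection{Refined decoupling}
Put $p_*=2+4/d$. In our coordinates, the cone decoupling theorem \cite[Theorem 1.2]{BD} says the following. If, for each $\tau\in\cD_K$, the Fourier transform of $F_\tau$ is supported within distance $K^{-2}$ of $\{\rho\gamma(\omega):\omega\in\tau,\ 1\le\rho\le2\}$, then
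\begin{equation}\label{BD}
\Bigl\|\sum_\tau F_\tau\Bigr\|_{p_*}^{p_*}\lesssim_\eps K^\eps\Bigl(\sum_\tau\|F_\tau\|_{p_*}^2\Bigr)^{1+2/d}\qquad\text{for every }\eps>0 .
\end{equation}

\begin{lemma}\label{refined}
Let $f\ne0$, and let $\Phi>0$ satisfy $\Phi(z+v)\le(1+|v|/r^2)^M\Phi(z)$ for all $z,v$. Then for every $\eps>0$,
\[
\int|u|^{p_*}W_r^{-2/d}\,\Phi\lesssim_\eps r^\eps\sum_{\theta\in\cD_r}\int|u_\theta|^2\,\Phi .
\]
\end{lemma}

\begin{proof}
We omit from all sums the cubes over which $f$ vanishes almost everywhere. Let $K$ be a large power of $2$, to be chosen in terms of $\eps$. For $\theta\in\cD_r$ put
\[
V_\theta(z)=\sup_v\frac{W_\theta(z+v)}{(1+K^{-2}|v|_\theta)^M},\qquad
\Psi(z)=\sup_v\frac{\Phi(z+v)}{(1+K^{-2}r^{-2}|v|)^M}.
\]
Then $W_\theta\le V_\theta\le K^{2M}W_\theta$ and $\Phi\le\Psi\le K^{2M}\Phi$. For a dyadic cube $\tau\subset Q$ of side at least $1/r$, put
\[
V_\tau=\sum_{\theta\in\cD_r,\ \theta\subset\tau}V_\theta,\qquad I(\tau)=\int|u_\tau|^{p_*}V_\tau^{-2/d}\,\Psi .
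\]
Suppose that $\tau$ has side at least $K/r$, and let $\tau'$ run over its $K^d$ dyadic subcubes of $1/K$ times its side. We claim that
\begin{equation}\label{onestep}
I(\tau)\le C_\eps K^\eps\sum_{\tau'}I(\tau'),
\end{equation}
with $C_\eps$ independent of $K$.

By \eqref{norms} and the monotonicity of the norms, each weight $U\in\{V_\tau,V_{\tau'},\Psi\}$ satisfies
\begin{equation}\label{slow}
U(z+v)\le C(1+K^{-2}|v|_\tau)^MU(z),
\end{equation}
with $C$ independent of $K$. After the change of variables $L_\tau$ we may assume that $\tau=Q$. H\"older's inequality gives, for $a_i\ge0$ and $v_i>0$,
\[
\Bigl(\sum a_i^2\Bigr)^{1+2/d}\Bigl(\sum v_i\Bigr)^{-2/d}\le\sum a_i^{p_*}v_i^{-2/d}.
\]
Let $B$ be a ball of radius $K^2$. Apply \eqref{BD} to the functions $\psi_Bu_{\tau'}$, and then the last inequality with $v_{\tau'}=V_{\tau'}(z_B)$. This gives
\[
\int_B|u_\tau|^{p_*}V_\tau^{-2/d}\Psi\lesssim_\eps K^\eps\sum_{\tau'}V_{\tau'}(z_B)^{-2/d}\Psi(z_B)\int|\psi_Bu_{\tau'}|^{p_*}.
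\]
Sum over a boundedly overlapping cover of $\R^N$ by such balls. By \eqref{slow} and the rapid decay of $\psi$,
\[
\sum_BV_{\tau'}(z_B)^{-2/d}\Psi(z_B)|\psi_B|^{p_*}\lesssim V_{\tau'}^{-2/d}\Psi .
\]
This proves \eqref{onestep}.

Fix $K$ so that $C_\eps\le K^\eps$. Starting from $Q$, iterate \eqref{onestep} until the cubes have side less than $K/r$. The total loss is at most $r^{2\eps}$. For each of the final cubes, $|u_\tau|^2\lesssim_K\sum_{\theta\subset\tau}|u_\theta|^2\lesssim V_\tau$, and so $I(\tau)\lesssim_K\sum_{\theta\subset\tau}\int|u_\theta|^2\Phi$. The left side of the lemma is $\lesssim_KI(Q)$, and $\eps$ is arbitrary.
\end{proof}

\subsection{Transversality}

\begin{lemma}\label{trans}
If $f_1,f_2$ are separated and $B=B(z_0,r)$, then
\[
\int_B|u_1|^2\,W_{2,r}\lesssim r^NA_{1,r}(z_0)A_{2,r}(z_0).
\]
\end{lemma}

\begin{proof}
By modulating the $f_i$ we may assume that $z_0=0$. Fix $\theta\in\cD_r$ meeting $U_2$, and a point $c\in\theta\cap U_2$. Let $\Pi_y=\{z:z\cdot\gamma(c)=y\}$.

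We first bound the energy of $u_1$ on $\Pi_y$. Consider the bilinear form
\[
\langle\xi,\xi'\rangle=\xi_y\xi_t'+\xi_t\xi_y'-\xi_x\cdot\xi_x',
\qquad\text{for which}\qquad
\langle\gamma(\omega),\gamma(c)\rangle=\tfrac12|\omega-c|^2 .
\]
On the Fourier support of $\psi_Bu_1$ we have $|\langle\xi,\xi\rangle|\lesssim1/r$. Since $c_0$ is small, we also have $\langle\xi,\gamma(c)\rangle\ge1/64$ there. Now
\[
\langle\xi+a\gamma(c),\xi+a\gamma(c)\rangle=\langle\xi,\xi\rangle+2a\langle\xi,\gamma(c)\rangle ,
\]
so every line parallel to $\gamma(c)$ meets this support in a set of length $O(1/r)$. The vector $\gamma(c)$ is the Euclidean normal of $\Pi_y$. Plancherel on $\Pi_y$, Cauchy--Schwarz along these lines, and \eqref{orth} give, for every $y$,
\begin{equation}\label{flux}
\int_{B\cap\Pi_y}|u_1|^2\lesssim r^{-1}\|\psi_Bu_1\|_2^2\lesssim r^{N-1}A_{1,r}(0).
\end{equation}

Next let $|y|\le r$ and $z\in\Pi_y\cap B(0,2r)$. By \eqref{norms}, $|z-y\bfe|_\theta\lesssim1$. Hence $W_{2,\theta}(z)\approx W_{2,\theta}(y\bfe)$ by \eqref{temperate}. The set $\Pi_y\cap B(0,2r)$ contains $y\bfe+(\Pi_0\cap B)$, which has $(N-1)$-dimensional measure $\approx r^{N-1}$. Therefore
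\[
\int_{-r}^rW_{2,\theta}(y\bfe)\,dy\lesssim r^{1-N}\int_{B(0,2r)}W_{2,\theta}\lesssim r\,(W_{2,\theta}*w_r)(0).
\]
The hyperplanes $\Pi_y$, $|y|\le r$, cover $B$. Together with \eqref{flux}, this gives
\[
\int_B|u_1|^2W_{2,\theta}\lesssim r^NA_{1,r}(0)\,(W_{2,\theta}*w_r)(0).
\]
Now sum over $\theta$.
\end{proof}

\section{Two transverse waves below the critical exponent}

We fix the following constants, all of which depend only on $n$:
\[
\kappa=\frac1{3d},\qquad D=2d+6,\qquad\Lambda=7D^{18d},\qquad C_1=2N\Lambda+7 .
\]
Let $J$ be the least positive integer with $\Lambda(1-\frac1{2d})^J\le\kappa$, and put
\[
\delta=\frac{\kappa}{2^JC_1},\qquad\eta_n=\frac\delta2,\qquad q=p-\frac\delta4 .
\]
Note that $2\delta<1/d$ and $q>2$. From now on we assume $\Hyp(s)$ for some $s\in(p,p+\eta_n]$.

\begin{proposition}\label{key}
Let $f_1,f_2$ be scalar and separated, with $\|f_i\|_s\le1$. Then
\[
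X_0=\{z:|u_1(z)|>h,\ |u_2(z)|>h\}
\]
satisfies $|X_0|\lesssim h^{-(p-\delta)}$ for all $h>0$.
\end{proposition}

\begin{proof}
The set is empty for $h\ge1$. By Lemma \ref{basic}, $A_{1,1}\gtrsim h^2$ within distance $1$ of $X_0$. By Lemma \ref{slice}, a maximal $1$-separated subset $Z$ of $X_0$ therefore has $\#Z\lesssim h^{-s}$. In particular $|X_0|\lesssim h^{-s}$, and it suffices to treat small $h$. Since $s\le5$, we may assume that $\#Z\le h^{-6}$. We suppose that
\begin{equation}\label{suppose}
|X_0|\ge h^{-(p-\delta)}
\end{equation}
and reach a contradiction when $h$ is below a threshold independent of $f_1,f_2$. Note that $\|f_i\|_2\le1$.

\medskip\noindent\emph{Step 1: the largest scale.}
Let $R_0$ be the least integer power of $2^{2^J}$ that is at least $h^{-6}$. For small $h$ we have $R_0\le h^{-7}$. Put $R_k=R_0^{D^k}$ and $\nu_k(z)=\#(Z\cap B(z,R_k/2))$. For $z\in X_0$,
\[
1\le\nu_0(z)\le\dots\le\nu_{18d}(z)\le h^{-6},
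\]
so $\nu_{k+1}(z)\le h^{-\kappa}\nu_k(z)$ for some $k<18d$. By pigeonholing there are $k<18d$, a number $\nu$, and a set $X_1\subset X_0$ with $|X_1|\gtrsim|X_0|/\log(1/h)$, such that
\[
\nu_k\ge\nu\quad\text{and}\quad\nu_{k+1}\le2h^{-\kappa}\nu\qquad\text{on }X_1 .
\]
Set $R=R_k$. Then $h^{-6}\le R\le h^{-\Lambda}$.

Let $Y\subset X_1$ be any $R$-separated set. The balls $B(z,R/2)$, $z\in Y$, are disjoint, and each contains at least $\nu$ points of $Z$. Hence
\begin{equation}\label{sparse}
\#Y\le\#Z\le R,\qquad\#\bigl(Y\cap B(z,R^D/4)\bigr)\le2h^{-\kappa}\quad(z\in Y).
\end{equation}

\medskip\noindent\emph{Step 2: the energy at the largest scale.}
We claim that for every such $Y$,
\begin{equation}\label{top}
\sum_{z\in Y}A_{i,R}(z)\lesssim h^{-\kappa}R^{-d-1},\qquad i=1,2 .
\end{equation}
Fix $\theta\in\cD_R$ and let $\mu$ be the probability measure with density $\pi_\theta*w_R$. By \eqref{norms}, $\int|v|\,d\mu(v)\lesssim R^2$. Define
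\[
T_z:L^2(\theta\times[1,2])\to L^2(\mu),\qquad T_zg(v)=Eg(z-v).
\]
Since $\iint\sup_yw_R(x,y,t)\,dx\,dt\lesssim1/R$, the bound \eqref{line} gives $\|T_z\|^2\lesssim R^{-d-1}$.

The operator $T_zT_{z'}^*$ has kernel $E1_\theta(z-z'-v+v')$ with respect to $\mu$. The function $\omega\mapsto z\cdot\gamma(\omega)$ is a polynomial of degree at most $2$ with supremum norm $|z|$ on $Q$. It therefore obeys the standard sublevel set bound $|\{\omega\in Q:|z\cdot\gamma(\omega)|\le a\}|\lesssim(a/|z|)^{1/2}$. Integrating first in $\rho$, we get
\[
|E1_\theta(z)|\lesssim\int_Q(1+|z\cdot\gamma(\omega)|)^{-1}\,d\omega\lesssim(1+|z|)^{-1/2}.
\]
Bounding the operator norm by the Hilbert--Schmidt norm, for $z\neq z'$,
\[
\|T_zT_{z'}^*\|^2\lesssim\iint\frac{1+|v|+|v'|}{1+|z-z'|}\,d\mu(v)\,d\mu(v')\lesssim\frac{R^2}{|z-z'|}.
\]
By \eqref{sparse}, for each $z\in Y$,
\[
\sum_{z'\in Y}\|T_zT_{z'}^*\|\lesssim h^{-\kappa}R^{-d-1}+R^{2-D/2}\lesssim h^{-\kappa}R^{-d-1}.
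\]
Schur's test gives $\sum_{z\in Y}\|T_zg\|^2\lesssim h^{-\kappa}R^{-d-1}\|g\|_2^2$. For $g=f_i1_\theta$ we have $\|T_zg\|^2=(W_{i,\theta}*w_R)(z)$. Summing over $\theta$ proves \eqref{top}.

\medskip\noindent\emph{Step 3: inequalities between the scales.}
For $0\le j\le J$ put $r_j=R^{2^{j-J}}$. These are powers of $2$, with $r_{j+1}=r_j^2$ and $r_J=R$. By \eqref{crude}, on $X_0$ the $4(J+1)$ functions $A_{i,r_j}$ and $W_{i,r_j}$ take values in $[ch^{2N\Lambda+2},1]$. So there are a set $X\subset X_1$ with $|X|\gtrsim(\log(1/h))^{-4J-5}|X_0|$, and positive numbers $\alpha_{ij},\beta_{ij}$, such that
\[
A_{i,r_j}\approx\alpha_{ij},\qquad W_{i,r_j}\approx\beta_{ij}\qquad\text{on }X .
\]
Let $Y_j$ be a maximal $r_j$-separated subset of $X$, and put
\[
\alpha_j=(\alpha_{1j}\alpha_{2j})^{1/2},\qquad\beta_j=(\beta_{1j}\beta_{2j})^{1/2},\qquad m=h^2|X|,\qquad m_j=r_j^N\,\#Y_j\,\alpha_j .
\]
For small $h$, \eqref{suppose} gives
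\begin{equation}\label{mlower}
m\ge h^{-2/d+2\delta}.
\end{equation}
We claim that
\begin{align}
m\beta_j&\lesssim m_j\alpha_j,\label{i1}\\
mh^{4/d}&\lesssim h^{-\delta}\beta_j^{2/d}m_{j+1}\qquad(j<J),\label{i2}\\
m_j(r_j\alpha_j)^{1/d}&\lesssim h^{-(N\Lambda+1)\delta},\label{i3}\\
m\lesssim m_0,\qquad m_J&\lesssim h^{-\kappa}R.\label{i4}
\end{align}
Each follows by taking the geometric mean of two estimates, one for $i=1$ and one for $i=2$.

For \eqref{i1}, sum Lemma \ref{trans} over the balls $B(z,r_j)$, $z\in Y_j$, which cover $X$. This gives $m\beta_{2j}\lesssim r_j^N\#Y_j\,\alpha_{1j}\alpha_{2j}=m_j\alpha_j$. By symmetry the same holds for $\beta_{1j}$.

For \eqref{i2}, apply Lemma \ref{refined} with $r=r_j$, $\eps=\delta/\Lambda$ and
\[
\Phi(z)=\sum_{z'\in Y_{j+1}}(1+|z-z'|/r_{j+1})^{-M}.
\]
This weight is $\gtrsim1$ on $X$. Using \eqref{orth} at the scale $r_{j+1}$, we get
\[
h^{2+4/d}\beta_{ij}^{-2/d}|X|\lesssim h^{-\delta}\sum_{\theta\in\cD_{r_j}}\int|u_{i,\theta}|^2\Phi\lesssim h^{-\delta}r_{j+1}^N\,\#Y_{j+1}\,\alpha_{i,j+1}.
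\]

For \eqref{i3}, note that $A_{i,r_j}\approx\alpha_{ij}$ on the disjoint balls $B(z,r_j/2)$, $z\in Y_j$. Lemma \ref{slice} gives $r_j^N\#Y_j\,\alpha_{ij}^{s/2}\lesssim r_j^{1-s/2}$, and hence $m_j(r_j\alpha_j)^{s/2-1}\lesssim1$. Now use $0\le s/2-1-1/d\le\delta/2$ and $r_j\alpha_j\gtrsim h^{2N\Lambda+2}$.

The first bound in \eqref{i4} follows from $|u_i|^2*w_{r_0}\lesssim A_{i,r_0}$, summed over $Y_0$. The second is \eqref{top} with $Y=Y_J$.

\medskip\noindent\emph{Step 4: the recursion.}
Put $\phi_j=r_jm/m_j$. Then \eqref{i1} says that $\beta_j\lesssim r_j\alpha_j/\phi_j$. Using \eqref{i2}, this bound, \eqref{i3} and \eqref{mlower}, in that order,
\begin{align*}
\phi_{j+1}=\frac{r_j^2m}{m_{j+1}}
&\lesssim h^{-\delta}\,r_j^2h^{-4/d}\beta_j^{2/d}\\
&\lesssim h^{-\delta}\,r_j^2h^{-4/d}(r_j\alpha_j)^{2/d}\phi_j^{-2/d}\\
&\lesssim h^{-(2N\Lambda+3)\delta}\,r_j^2h^{-4/d}m_j^{-2}\phi_j^{-2/d}\\
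&=h^{-(2N\Lambda+3)\delta}\,(h^{2/d}m)^{-2}\phi_j^{2-2/d}
\ \le\ h^{-C_1\delta}\phi_j^{2-2/d}.
\end{align*}
Thus $\bar\phi_j=\max(1,\phi_j)$ satisfies $\bar\phi_{j+1}\lesssim h^{-C_1\delta}\bar\phi_j^{\,2-1/d}$. By \eqref{i4}, $\bar\phi_0\lesssim r_0=R^{2^{-J}}$. After $J$ steps, the choices of $J$ and $\delta$ give
\[
\phi_J\lesssim h^{-2^JC_1\delta}R^{(1-\frac1{2d})^J}\le h^{-2\kappa}.
\]
By \eqref{i4} again, $m=\phi_Jm_J/R\lesssim h^{-3\kappa}=h^{-1/d}$. Since $2\delta<1/d$, this contradicts \eqref{mlower} for small $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{broad}]
First let the $f_i$ be scalar. We may assume that $\|f_1\|_q^q+\|f_2\|_q^q=1$ and $h<1$. Let $g_i=f_i1_{\{|f_i|\le2/h\}}$. Then
\[
\|f_i-g_i\|_1\le\tfrac h2\|f_i\|_2^2\le\tfrac h2,\qquad\|g_i\|_s^s\le(2/h)^{s-q}.
\]
So $|Eg_i|>h/2$ wherever $|Ef_i|>h$. By Proposition \ref{key} and homogeneity, the set in question has measure
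\[
\lesssim\bigl(h^{-1}h^{-(s-q)/s}\bigr)^{p-\delta}\le h^{-(p-\delta)-(s-q)}\le h^{-q},
\]
because $s-q\le3\delta/4$.

For Hilbert-valued functions we may assume, by monotone convergence, that the space has finite dimension. Pair $f_1$ and $f_2$ with the same standard complex Gaussian vector, obtaining scalar functions $\tilde f_1,\tilde f_2$. Then $\mathbb E\|\tilde f_i\|_q^q=C_q\|f_i\|_q^q$. At each point where $|Ef_1|,|Ef_2|>h$, we have $|E\tilde f_1|,|E\tilde f_2|>ch$ with probability at least $1/2$, for an absolute constant $c>0$. Apply the scalar estimate and take expectations.
\end{proof}

\section{The endpoint estimate on one dyadic shell}

A \emph{block of level $j\ge0$} is a cube $\tau\subset Q$ of side $2^{-j}$ that is a union of dyadic cubes of side $2^{-j-1}$. Each point lies in at most $2^d$ blocks of a given level. The \emph{cells} of $\tau$ are its $4^d$ dyadic subcubes of side $2^{-j-2}$. Two cells are \emph{adjacent} if their closures meet. We use two properties:
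\begin{itemize}
\item two non-adjacent cells of $\tau$ are at distance at least a quarter of the side of $\tau$;
\item any family of pairwise adjacent cells of $\tau$ lies in a block $\tau'\subset\tau$ of level $j+1$, since in each coordinate their positions take at most two consecutive values.
\end{itemize}

Let $f\in L^p(Q\times[1,2])$ take values in a separable Hilbert space, and extend it by zero. With $3\tau$ denoting the concentric triple of $\tau$, put
\[
u_\tau=E(f1_\tau),\qquad a_\tau=\Bigl(\frac1{|\tau|}\int_{3\tau}\int_1^2|f|^q\,d\rho\,d\omega\Bigr)^{1/q},\qquad h_\tau=|\tau|a_\tau .
\]
By H\"older's inequality, $\|u_\tau\|_\infty\le h_\tau$. If two blocks $\tau,\tau'$ intersect and have levels $j<j'$, then $3\tau'\subset3\tau$. Since $q>2$, it follows that
\begin{equation}\label{geom}
h_{\tau'}\le2^{-(j'-j)/2}h_\tau .
\end{equation}

\begin{proposition}\label{shell}
Let $0<\vartheta\le1$, and suppose that $\|u_\tau\|_\infty\le\vartheta h_\tau$ for every block $\tau$. Then
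\[
|\{|Ef|>\lambda\}|\lesssim\vartheta^{p-q}\lambda^{-p}\|f\|_p^p\qquad(\lambda>0).
\]
In particular this holds with $\vartheta=1$ for every $f$.
\end{proposition}

\begin{proof}
Let $H=\lambda/\vartheta$, and call a block \emph{large} if $h_\tau>H$. For a large block put
\[
t_\tau=\lambda\,(H/h_\tau)^{(p-q)/(2q)} .
\]
Let $\Omega_\tau$ be the set of $z$ for which there are non-adjacent cells $\theta,\theta'$ of $\tau$ with $|u_\theta(z)|>t_\tau$ and $|u_{\theta'}(z)|>t_\tau$. Let $\Omega$ be the union of the $\Omega_\tau$ over all large blocks.

Fix $z\notin\Omega$. We construct a chain of blocks, starting with $\tau_0=Q$. If $\tau_j$ is large, its cells $\theta$ with $|u_\theta(z)|>t_{\tau_j}$ are pairwise adjacent. So there is a block $\tau_{j+1}\subset\tau_j$ of level $j+1$ with
\[
|u_{\tau_j}(z)|\le|u_{\tau_{j+1}}(z)|+4^dt_{\tau_j}.
\]
By \eqref{geom} we reach a first block $\tau_k$ that is not large, and then $|u_{\tau_k}(z)|\le\vartheta H=\lambda$. Also by \eqref{geom}, $h_{\tau_j}>2^{(k-1-j)/2}H$ for $j<k$, so $\sum_{j<k}t_{\tau_j}\lesssim\lambda$. Hence $|Ef|\le C\lambda$ outside $\Omega$, and it remains to bound $|\Omega|$.

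Let $\tau$ be a large block of side $\ell$. Since $dp-N=d$, we have $\ell^{-N}h_\tau^p=|\tau|a_\tau^p$. Also $\|f^\tau\|_q\le a_\tau$. So \eqref{rescale} and Theorem \ref{broad} give
\[
|\Omega_\tau|\lesssim\ell^{-N}(h_\tau/t_\tau)^q=\vartheta^{p-q}\lambda^{-p}\,|\tau|a_\tau^p\,(H/h_\tau)^{(p-q)/2}.
\]
Let $g(\omega)=\int_1^2|f(\omega,\rho)|^q\,d\rho$, and let $\mathcal M$ be the Hardy--Littlewood maximal operator on $\R^d$. Then $a_\tau^q\lesssim\mathcal Mg(\omega)$ for $\omega\in\tau$. Therefore
\[
|\Omega|\lesssim\vartheta^{p-q}\lambda^{-p}\int_Q\mathcal Mg(\omega)^{p/q}\sum_{\tau\ni\omega,\ \tau\text{ large}}(H/h_\tau)^{(p-q)/2}\,d\omega .
\]
By \eqref{geom}, for each $i\ge0$ only $O(1)$ blocks containing $\omega$ have $2^iH<h_\tau\le2^{i+1}H$. So the inner sum is $O(1)$. Since $p/q>1$, the maximal theorem bounds the integral by $C\int g^{p/q}\le C\|f\|_p^p$.
\end{proof}

We record two consequences. For scalar $f$ and $T\ge1$ define
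\[
\mathcal A_Tf(z)=\Bigl(\frac1{2T}\int_{-T}^T|Ef(z+y\bfe)|^2\,dy\Bigr)^{1/2},\qquad E^\#f(z)=\sup_{|y|\le1}|Ef(z+y\bfe)| .
\]

\begin{lemma}\label{thick}
For all $\lambda>0$,
\[
|\{\mathcal A_Tf>\lambda\}|\lesssim T^{-(p-q)/2}\lambda^{-p}\|f\|_p^p,\qquad|\{E^\#f>\lambda\}|\lesssim\lambda^{-p}\|f\|_p^p .
\]
\end{lemma}

\begin{proof}
Regard $F(\omega,\rho)=f(\omega,\rho)e^{2\pi i\rho y}$ as taking values in $L^2([-T,T],dy/2T)$. Then $|F|=|f|$ and $|EF|=\mathcal A_Tf$. By \eqref{line} and H\"older's inequality, $F$ satisfies the hypothesis of Proposition \ref{shell} with $\vartheta=T^{-1/2}$. This gives the first bound. The second follows from it, because the one-dimensional Sobolev inequality gives $E^\#f\lesssim\mathcal A_1f+\mathcal A_1(\rho f)$.
\end{proof}

\section{The whole cone}

\begin{proof}[Proof of Theorem \ref{main}]
Use the orthogonal coordinates
\[
\Bigl(\xi_1,\dots,\xi_{n-1},\frac{\xi_{n+1}+\xi_n}{\sqrt2},\frac{\xi_{n+1}-\xi_n}{\sqrt2}\Bigr).
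\]
In them the cone, minus one ray, is $\{\rho\gamma(\omega):\rho>0,\ \omega\in\R^d\}$, and $d\sigma$ is a constant multiple of $\rho^{d-1}d\rho\,d\omega$. Finitely many rotations of the sector $\omega\in Q$ cover $\mathcal C$, so we may assume that $f$ is supported in this sector. For $k\in\mathbb Z$ and $(\omega,\rho)\in Q\times[1,2]$ put
\[
f_k(\omega,\rho)=2^{kd}\rho^{d-1}f(2^k\rho\gamma(\omega)),\qquad u^{(k)}(z)=Ef_k(2^kz),\qquad b_k=2^{-kN}\|f_k\|_p^p .
\]
Then $(f\,d\sigma)^\vee$ is a constant multiple of $\sum_ku^{(k)}$. Since $dp=N+d$,
\[
b:=\sum_kb_k\approx\|f\|_{L^p(d\sigma)}^p .
\]
Proposition \ref{shell} gives
\begin{equation}\label{one}
|\{|u^{(k)}|>\mu\}|\lesssim\mu^{-p}b_k\qquad(\mu>0).
\end{equation}

Next we show that distant shells are rarely large at the same point. Let $l<k$, $T=2^{k-l}$, and $G=\{|u^{(l)}|>\mu,\ |u^{(k)}|>\mu\}$. Write
\[
|G|=\int_{\R^N}\Bigl(2^{l-1}\int_{|y|\le2^{-l}}1_G(z+y\bfe)\,dy\Bigr)dz .
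\]
The expression in brackets vanishes unless $E^\#f_l(2^lz)>\mu$. By Chebyshev's inequality it is at most $\min\{1,\mu^{-2}\mathcal A_Tf_k(2^kz)^2\}$. Split the integral according to whether $\mathcal A_Tf_k(2^kz)\le\eps\mu$. Lemma \ref{thick} gives
\[
|G|\lesssim\eps^2\mu^{-p}b_l+T^{-(p-q)/2}(\eps\mu)^{-p}b_k .
\]
Choose $\eps^{p+2}=T^{-(p-q)/2}$. With $c_1=(p-q)/(p+2)>0$ we obtain
\begin{equation}\label{two}
|\{|u^{(l)}|>\mu,\ |u^{(k)}|>\mu\}|\lesssim2^{-c_1(k-l)}\mu^{-p}(b_l+b_k).
\end{equation}

Let $\mathcal N_\mu(z)$ be the number of $k$ with $|u^{(k)}(z)|>\mu$. If $\mathcal N_\mu(z)\ge\nu\ge2$, then two of these indices differ by at least $\nu-1$. So \eqref{one} and \eqref{two} give
\[
|\{\mathcal N_\mu\ge\nu\}|\lesssim2^{-c_1\nu}\mu^{-p}b\qquad(\nu=1,2,\dots).
\]
Fix an integer $C_2\ge(p+1)/c_1$, and let $\lambda>0$. The set
\[
\bigcup_{i\ge0}\{\mathcal N_{2^{-i}\lambda}\ge1+C_2i\}
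\]
has measure $\lesssim\sum_{i\ge0}2^{-i}\lambda^{-p}b\lesssim\lambda^{-p}b$. Outside it, $\mathcal N_\lambda=0$ and
\[
\sum_k|u^{(k)}|\le\sum_{i\ge1}2^{1-i}\lambda\,\mathcal N_{2^{-i}\lambda}\le C_2\lambda\sum_{i\ge1}i\,2^{1-i}\lesssim\lambda .
\]
This proves \eqref{endpoint}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (a) follows from Theorem \ref{main} and the duality of $L^{p',1}$ and $L^{p,\infty}$.

For (b), let $\|f\|_{L^p(d\sigma)}=1$. Then $|(f\,d\sigma)^\vee|\le C$, and so
\[
\int_{B(0,R)}|(f\,d\sigma)^\vee|^p\lesssim\int_0^C\lambda^{p-1}\min(R^N,\lambda^{-p})\,d\lambda\lesssim\log R .
\]

For (c), return to the standard coordinates $(x,t)\in\R^n\times\R$. Let $g\ge0$ be smooth, radial, nonzero and supported in $1<|\xi|<2$. By stationary phase, $|(g\,d\sigma)^\vee(x,t)|\gtrsim t^{-d/2}$ when $t\ge C$ and $\bigl||x|-t\bigr|\le c$. Hence $\int_{B(0,R)}|(g\,d\sigma)^\vee|^p\gtrsim\log R$ for large $R$, and
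\begin{equation}\label{lower}
|\{|(g\,d\sigma)^\vee|>\lambda\}|\gtrsim\lambda^{-2n/d}=\lambda^{-p}\qquad\text{for small }\lambda .
\end{equation}
So (b) is sharp, and $(g\,d\sigma)^\vee\notin L^{p,r}$ for $r<\infty$.

Finally, let $g_k(\xi)=2^{-kd/p}g(2^{-k}\xi)$ for $1\le k\le K$. By scaling, each $g_k$ satisfies \eqref{lower} with the same constant. The extensions of the $g_k$ tend to zero at infinity. Modulate the $g_k$ so that their extensions are translated far apart, and let $f$ be the sum. Then $\|(f\,d\sigma)^\vee\|_{L^{p,\infty}}\gtrsim K^{1/p}$. On the other hand, $|f|\lesssim|\xi|^{-d/p}1_{\{2\le|\xi|\le2^{K+1}\}}$, so $\|f\|_{L^{p,r}(d\sigma)}\lesssim K^{1/r}$. Letting $K\to\infty$ rules out $r>p$.
\end{proof}

\end{document}
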